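\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.4em,label=\textup{(\roman*)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
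\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{HH}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Lo}{\otimes^{\mathrm{L}}}

\begin{document}
\title[Non-commutative resolutions of threefold singularities]
{Non-commutative resolutions of log terminal threefold singularities\\
with an application to smoothings of rational double points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-commutative resolution, finite global dimension, silting object, link, compound Du Val singularity, Weyl group}
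\subjclass[2020]{Primary 14A22, 14B05; Secondary 14B07, 14E30, 16E10}
\begin{abstract}
An isolated complex log terminal threefold singularity has a non-commutative resolution if and only if the second homology group of its link is torsion free. For the total space of a smoothing of a rational double point, this says that the monodromy is a parabolic quasi-Coxeter element of the Weyl group.
\end{abstract}
\maketitle

\section{Introduction}
We determine which isolated log terminal threefold singularities have a non-commutative resolution. The answer depends only on the topology of the link. For compound Du Val (cDV) singularities it can be read off from one element of a Weyl group.

Following H.~Dao, O.~Iyama, R.~Takahashi and C.~Vial \cite{DITV}, a \emph{non-commutative resolution} (NCR) of a noetherian ring $R$ is a ring $\End_R(M)$ of finite global dimension, where $M$ is a faithful finite $R$-module. They ask which rings have one \cite[Question 1.2]{DITV}. Artinian rings do by M.~Auslander \cite{Aus}, and so do reduced complete curve singularities \cite{Leu}. A normal surface singularity has an NCR exactly when it is rational \cite[\S3]{DITV}. One may then take for $M$ the sum of J.~Wunram's special reflexive modules \cite{Wun,IW}.

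In dimension three most is known about \emph{crepant} NCRs. M.~Van den Bergh proved that a Gorenstein terminal singularity has one precisely when it has a small resolution \cite{VdB1,VdB2}. Such a singularity is the total space of a smoothing of a rational double point (RDP). T.~S.~Gustavsen and R.~Ile showed that a small resolution is the blowing-up in a deformation of the Wunram module \cite{GI}. In general the smoothing acquires a small resolution only after a base change, and a factorial cDV point has no crepant NCR \cite{Dao}. NCRs are also known for large classes of quotient singularities \cite{SVdB}. Our main result (Theorem \ref{thm.main}) assumes neither a small resolution nor a group action.

\begin{thm*}
Let $R$ be the complete local ring of an isolated log terminal threefold singularity over $\CC$, with link $L$. Then $R$ has an NCR if and only if $H_2(L,\ZZ)$ is torsion free.
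\end{thm*}

For smoothings of RDPs we obtain the following (cf.\ Theorem \ref{thm.cdv}).

\begin{cor}
The total space of a one-parameter smoothing of an RDP has an NCR if and only if the monodromy is a product $s_{\alpha_1}\cdots s_{\alpha_r}$ of reflections, $r\geq0$, where the roots $\alpha_1,\dots,\alpha_r$ are part of a basis of the root lattice.
\end{cor}

By E.~Brieskorn \cite{Bri}, small resolutions correspond to $r=0$. For instance, $x^2+y^3+z^5+t^n$ with $n\geq2$ has a small resolution only when $30$ divides $n$. It has an NCR exactly when $\gcd(n,30)\notin\{6,10,15\}$; see Example \ref{ex.E8}.

The substance of the theorem is the existence. We enlarge the derived category of a resolution by finite dimensional pieces until it has a silting object, and then improve that object until it is a module. The decisive step is Proposition \ref{prop.lift}, where the vanishing of $K_{-1}$ and $\HH_{-1}$ of a thickened exceptional divisor produces a complex with prescribed endomorphisms. The gluing of categories and the Auslander sheaves are adapted from A.~Kuznetsov and V.~Lunts \cite{KL}. Their categorical resolutions exist for all singularities, but need not come from rings. Our use of R.~Thomason's density theorem is in the spirit of A.~Efimov's finiteness obstruction \cite{Efi}.

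Section \ref{sec.prel} contains preliminaries on silting objects. In Section \ref{sec.res} we use the hypothesis on the link to find a resolution with rational exceptional divisors. Section \ref{sec.thick} treats the thickened exceptional divisor. The main theorem is proved in Section \ref{sec.main} and applied to RDPs in Section \ref{sec.rdp}.

\section{Preliminaries}\label{sec.prel}
\subsection{Singularities}
Throughout, $(R,\fm)$ is the complete local ring of an isolated log terminal (in particular $\QQ$-Gorenstein) threefold singularity over $\CC$. Put $X=\Spec R$ and $U=X\setminus\{\fm\}$, and let $L$ be the link. Note that $H_2(L,\ZZ)\cong H^3(L,\ZZ)$. All modifications of $X$ below are blowing-ups in $\fm$-primary ideals, so they descend to an algebraic representative. Topological statements refer to a small contractible neighbourhood of the singular point.

\subsection{Silting objects}
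A \emph{category} is an $R$-linear, pretriangulated, idempotent complete dg category. Quotients and tensor products are idempotent completed. We write $\RHom$ for the morphism complex, $\Hom^i$ for its cohomology, and $\langle N\rangle$ for the thick subcategory generated by $N$.

A category is \emph{finite} if all $\Hom^i(G,H)$ are finite over $R$ and vanish for $i\gg0$. It is \emph{proper} if all $\bigoplus_i\Hom^i(G,H)$ have finite length. We call it \emph{regular} if the representable dg modules are exactly those whose values have finite total cohomology over $R$. Examples are $\Perf Y$ for $Y$ regular and projective over $R$, proper categories with a full exceptional collection, and the gluing of two regular categories along a bimodule with finite total cohomology.

A complex is \emph{connective} if it has no cohomology in positive degrees. An object $T$ is \emph{presilting} if $\REnd T$ is connective, and \emph{silting} if moreover it generates the category.

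\begin{lem}\label{lem.silt}
Let $N$ be a presilting object of a finite category $\cC$.
\begin{enumerate}
\item If $N\oplus T$ is silting and $N'\to T$ is a right $\add N$-approximation, then $N\oplus\fib(N'\to T)$ is silting.
\item The morphism complex from $G$ to $H$ in $\cC/\langle N\rangle$ is the cone of
\[\RHom(N,H)\Lo_{\REnd N}\RHom(G,N)\longrightarrow\RHom(G,H).\]
Hence the quotient is finite, and a silting object $N\oplus T$ of $\cC$ stays silting in it.
\item If $\cC/\langle N\rangle$ has a silting object, then so does $\cC$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) is \cite[2.31]{AI}, and (ii) is the usual formula for a localisation. (iii) is \cite[3.7]{IY}; the Verdier quotient is already idempotent complete by \cite[3.6]{IY}, since $\cC$ is Krull--Schmidt.
\end{proof}

We need a dg form of Auslander's theorem; compare N.~Hanihara \cite{Han}.

\begin{lem}\label{lem.aus}
Let $B$ be a connective dg $R$-algebra whose cohomology has finite length. Then $B\simeq e\tilde Be$ for an idempotent $e$ in another such algebra $\tilde B$, where $\Perf\tilde B$ has a full exceptional collection.
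\end{lem}
\begin{proof}
We may assume that $B$ lives in degrees $[-m,0]$ with $H^{-m}B\neq0$. Choose a non-zero sub-bimodule $J\subseteq H^{-m}B$ killed by the radical of $H^0B$ and divide by the dg ideal $J[m]$. Repeating this gives $B=B_n\to B_{n-1}\to\dots\to B_0=0$. Put $\tilde B=\tau_{\leq0}\REnd_B(\bigoplus B_j)$.

Let $G,H$ be $B_{n-1}$-modules with cohomology in degrees $[-m,0]$. The fibre of $G\Lo_BB_{n-1}\to G$ is $G\Lo_BJ[m+1]$, so $\tau_{\leq0}\RHom(G,H)$ is the same over $B$ and over $B_{n-1}$. By induction the $B_j$ with $j<n$ generate a subcategory of $\Perf\tilde B$ with a full exceptional collection. The same observation shows that $c=\fib(B_n\to B_{n-1})$, formed in $\Perf\tilde B$, is left orthogonal to this subcategory. Since $\RHom_B(J[m],B)$ lives in degrees $\geq0$,
\[\REnd c=\cone\bigl(\tau_{\leq0}\RHom_B(B_{n-1},B)\to B\bigr)=H^0B/\operatorname{ann}J,\]
which is semisimple.
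\end{proof}

\subsection{Stabilisations}
Fix an artinian quotient $\bar R$ of $R$.

\begin{defn}
A \emph{stabilisation} of a proper $\bar R$-linear category $\cC$ is a proper $\bar R$-linear category $\cC'$ containing $\cC$ as a full subcategory, such that the inclusion has a left adjoint $\pi$ and $\ker\pi\simeq\cC'/\cC$ has a silting object.
\end{defn}

\begin{lem}\label{lem.move}
Let $T$ be a silting object in a stabilisation of $\cC$. Let $P\in\cC$ be such that $\RHom(P,\pi T)$ is connective, and let $A$ be either $\bar R$ or $\tau_{\leq0}\REnd P$. Then $\cC$ has a stabilisation with a silting object $e\oplus T'$ such that
\[\REnd e=A,\qquad \pi e=P,\qquad \pi T'=\fib(P'\to\pi T).\]
Here $P'\in\add P$ and the map correspond to the projective cover of the $H^0A$-module $\Hom^0(P,\pi T)$.
\end{lem}
\begin{proof}
Adjoin to the given stabilisation $\cC'$ an object $e$ with $\REnd e=A$, $\RHom(e,G)=\RHom(P,\pi G)$ and $\RHom(G,e)=0$ for $G\in\cC'$. Extend $\pi$ by $e\mapsto P$. It is still left adjoint to the inclusion of $\cC$. The quotient by $\cC$ is glued from $\cC'/\cC$ and $\Perf A$, so it has a silting object by Lemma \ref{lem.silt} (iii). Now $e\oplus T$ is silting; apply Lemma \ref{lem.silt} (i).
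\end{proof}

\section{A resolution with rational exceptional divisors}\label{sec.res}
\begin{defn}
A \emph{tower} is a sequence $Y_r\to\dots\to Y_0=X$ of projective birational maps of normal schemes which are isomorphisms over $U$, with the following properties. On each $Y_i$, the canonical divisor and every prime divisor $D$ exceptional over $X$ are $\QQ$-Cartier, and $(Y_i,D)$ is purely log terminal (plt). Each map contracts a single prime divisor $F$, and $-F$ is relatively ample.
\end{defn}

The reduced closed fibre is denoted $E$. The next lemma replaces the computation sequences on a rational surface singularity.

\begin{lem}\label{lem.chain}
Let $Z\neq0$ be an effective exceptional divisor on $Y_r$. Then $Z$ has a component $D$ with $H^2(\OO(D-Z)/\OO(-Z))=0$.
\end{lem}
\begin{proof}
Let $g\colon Y'\to Y$ be a step of the tower and assume the claim on $Y$. Given $Z'$ on $Y'$, let $z$ be the coefficient of $F$, put $Z=g_*Z'$, and write $K_{Y'}+Z'=g^*(K_Y+Z)+bF$. Then $b=a+z-\ord_FZ$, where $a>-1$ is the discrepancy of $F$.

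Suppose $z>0$ and $b>0$. By duality, a non-zero functional on $H^2(\OO(F-Z')/\OO(-Z'))$ gives a non-zero section of $\OO(K_{Y'}+Z')/\OO(K_{Y'}+Z'-F)$ outside finitely many points. As $F$ is normal, a power of it is a non-zero section of a line bundle $\OO(m(K_{Y'}+Z'))|_F$. This bundle is negative on the curves contracted by $g$, which cover $F$. So there is no such functional, and $F$ is the required component.

Otherwise $z=0$ or $b\leq0$, which forces $Z\neq0$. Choose $D$ for $Z$ and let $D'$ be its strict transform. We have $z\leq\lceil\ord_F(Z-D)\rceil$: if $b\leq0$ this follows from the plt inequality $a-\ord_FD>-1$. Hence $\OO(D-Z)\subseteq g_*\OO(D'-Z')$. Put $\mathcal B=\OO(D'-Z')/\OO(-Z')$. We get a generic isomorphism $\OO(D-Z)/\OO(-Z)\to g_*\mathcal B$, so $H^2(g_*\mathcal B)=0$. Since $\mathrm R^1g_*\mathcal B$ has finite support, $H^2(\mathcal B)=0$.
\end{proof}

Call a point of $(Y_r,E)$ \emph{abelian} if the germ is the quotient of $\CC^3$, with a union of coordinate planes, by a finite diagonal group. For Seifert bundles, the relation between torsion and genus in the next lemma is due to J.~Koll\'ar \cite{Kol}.

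\begin{lem}\label{lem.top}
Assume that $H_2(L,\ZZ)$ is torsion free, that all points of $Y=Y_r$ are abelian, and that the components of $E$ are rational. Then the Borel--Moore group $H_3^{\mathrm{BM}}(Y,\ZZ)$ vanishes, and every curve in the singular locus $\varSigma$ of $Y$ is rational.
\end{lem}
\begin{proof}
As $Y$ is a rational homology manifold, $H^3(E,\QQ)=H^3(Y,\QQ)$ embeds in the cohomology of a resolution. It is therefore pure of weight $3$ \cite[1.12]{Ste}, hence zero since the components are rational. So $H_3^{\mathrm{BM}}(Y)$ is finite. Since $H^4(E)$ is free, also $H_3(E)=0$. Then $H_3^{\mathrm{BM}}(Y)$ embeds in $H_3^{\mathrm{BM}}(U)=H^3(L)$ and vanishes.

Let $\mathcal G$ be the cone of the map from $\ZZ_Y[6]$ to the topological dualising complex. Its cohomology sheaves have finite stalks and are supported on $\varSigma$. The exact sequence $H_3^{\mathrm{BM}}(Y)\to\mathbb H^{-3}(\mathcal G)\to H^4(E)$ shows that the finite group $\mathbb H^{-3}(\mathcal G)$ is zero. Since $\dim\varSigma\leq1$, the group $H^1(\varSigma,\mathcal H^{-4}\mathcal G)$ is a subquotient of it, and vanishes too.

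Let $C^\circ$ be a small Zariski open subset of a curve in $\varSigma$ of geometric genus $\gamma$. Along $C^\circ$ the transversal singularity is $\CC^2/\mu_m$ with $m>1$, and $\mathcal H^{-4}\mathcal G$ is the local system of its local fundamental groups. The character on the normal line to a component of $E$ identifies it with the constant sheaf $\ZZ/m$. The map $H^1_c(C^\circ,\ZZ/m)\to H^1(C^\circ,\ZZ/m)$ has image $(\ZZ/m)^{2\gamma}$ and factors through $H^1(\varSigma,\mathcal H^{-4}\mathcal G)$. Thus $\gamma=0$.
\end{proof}

\begin{prop}\label{prop.res}
If $H_2(L,\ZZ)$ is torsion free, there is a tower such that $Y_r$ is regular and $E$ is a simple normal crossing divisor with rational components.
\end{prop}
\begin{proof}
Begin with a plt blowing-up $Y_1\to X$ \cite[Lemma 1]{Xu}. Its exceptional divisor is a log del Pezzo surface, hence rational. At a point of $E$, pass to the abelian cover, \'etale in codimension one, on which $K$ and $E$ become Cartier. By adjunction the preimage of $E$ is smooth or an RDP. So all points are abelian except finitely many of the following kind: the germ is $\tilde Y/G$ with $G$ finite abelian, and $E$ is the image of an RDP $\{t=0\}\subset\tilde Y$ with smooth complement.

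We improve such a point. The action of $G$ on the RDP lifts to a finite group acting on $\CC^2$. After linearisation it commutes with the grading. By equivariant versality \cite{Rim} there are semi-invariant coordinates in which $\tilde Y$ is
\[g(x,y,z)+\textstyle\sum_ic_i(t)m_i(x,y,z)=0.\]
Here $g$ has degree $h$ for weights $w$, and the $m_i$ are a basis of its Milnor algebra, of degrees $d_i<h$. Not all $c_i$ vanish. Write $a/b=\min_i\ord(c_i)/(h-d_i)$ and blow up with weights $(aw,b)$. The result is the quotient by $G\times\mathbb G_m$ of
\[g+\textstyle\sum_is^{-a(h-d_i)}c_i(s^bt)m_i=0,\qquad (x,y,z,t)\neq0,\]
with exceptional divisor $F=\{s=0\}$. Along $t=0$ this hypersurface is smooth and $s,t$ are part of a coordinate system. These points are abelian, and the new double curve is a quotient of $\PP^1$. In the chart $t=1$ the divisor $s=0$ is a non-central fibre of the miniversal deformation of $g$. Its singularities are RDPs with smaller Milnor numbers. So the new non-abelian points are of the same kind as before, the tower is prolonged, and $F$ is again a log del Pezzo surface.

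After finitely many steps we reach $Y'$ with only abelian points, rational components and rational double curves. Its singular curves are rational by Lemma \ref{lem.top}. Apply D.~Bergh's destackification \cite[1.2]{Ber} to the canonical stack of $(Y',E)$. It is a sequence of root stacks and of blowing-ups in smooth centres having normal crossings with the boundary. It is functorial for smooth stabiliser preserving maps, and the final coarse pair is smooth with simple normal crossings. Taking the components of each centre one at a time, the coarse spaces prolong our tower.

By functoriality the centres are torus invariant in the local models $[\CC^3/G]$. Hence a new divisor over a point of $Y'$ is toric. Any other new divisor lies over a singular or double curve $C$, because elsewhere the pair is locally homogeneous along $E$. At a general point of $C$ it corresponds to a ray in a two-dimensional cone. One edge of this cone is singled out by a component of $E$, so monodromy fixes the ray. The divisor is therefore birational to $C\times\PP^1$.
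\end{proof}

From now until Proposition \ref{prop.dg} we assume that $H_2(L,\ZZ)$ is torsion free and fix such a resolution $Y=Y_r$. Since $X$ is rational, there is an effective divisor $Z^\circ$ with support $E$ such that $\OO_Y(1)=\OO_Y(-Z^\circ)$ is very ample and $H^{>0}(\OO_Y(j))=0$ for all $j\geq0$. Put $Z=2Z^\circ$. Then
\begin{equation}\label{eq.van}
H^{>0}(\OO_Z(j))=0\qquad(j\geq0).
\end{equation}
Let $\bar R$ be the image of $R$ in $H^0(\OO_Z)$. Hochschild homology is taken over $\CC$.

\begin{lem}\label{lem.K}
$K_{-1}(Z)=0$ and $\HH_{-1}(Z)=0$.
\end{lem}
\begin{proof}
The dual complex of $E$ is contractible \cite[Thm.~2]{dFKX}. We use the Mayer--Vietoris spectral sequences for the components $D$ and the double curves $C$ of $E$. They give $H^1(\OO_E)=0$, and $H^2(\OO_E)=0$ implies that each $C$ is rational. Then both $H^3(E,\ZZ)$ and the Nisnevich group $H^2(E,\OO_E^*)$ equal the cokernel of $\bigoplus\Pic D\to\bigoplus\Pic C$. The former is $H_3^{\mathrm{BM}}(Y,\ZZ)=0$ by Lemma \ref{lem.top}.

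The nilradical of $\OO_Z$ has no $H^2$, since $H^1(\OO_E)=H^2(\OO_Z)=0$. So $H^2(Z,\OO_Z^*)=0$ by the exponential sequence. Also $H^1_{\mathrm{Nis}}(Z,\ZZ)=0$, as it is computed by the dual complex. The Nisnevich sheaves $\mathcal K_1$, $\mathcal K_0$ and $\mathcal K_{-1}$ are $\OO^*$, $\ZZ$ and $0$; for the last see \cite[3.7]{Dri}. Nisnevich descent gives $K_{-1}(Z)=0$.

By Zariski descent \cite{Kel}, $\HH_{-1}(Z)$ is built from subquotients of $H^1(\OO_Z)=0$ and $H^2(\Omega_Z^1)$. The latter is a quotient of $H^2(\Omega^1_Y)$, computed on an algebraic representative. By the residue sequence and $H^1(\OO_D)=0$, this embeds in $H^2(\Omega_Y^1(\log E))$. That group vanishes for an isolated rational threefold singularity \cite[Thm.~B]{MOP}.
\end{proof}

\section{The thickened exceptional divisor}\label{sec.thick}
We prove that $\Perf Z$ has a stabilisation with a silting object. Lemma \ref{lem.chain} gives divisors $0=Z_0<Z_1<\dots<Z_N=Z$ with $E_j=Z_j-Z_{j-1}$ prime and
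\begin{equation}\label{eq.chain}
H^2(\OO_{E_j}(-Z_{j-1}))=0.
\end{equation}
Put $I_j=\OO(-Z_j)/\OO(-Z)$ and $\cA=\sEnd_Z(\bigoplus_{j<N}I_j)$; cf.\ \cite[\S5]{KL}. A right $\cA$-module $M$ has components $M_0,\dots,M_{N-1}$. The locally projective module $P_j$ corresponding to $I_j$ has components
\[(P_j)_i=\sHom(I_i,I_j)=I_{\max(i,j)}(Z_i),\]
and $P_N=0$. Hence $\Delta_j=P_{j-1}/P_j$ has $i$-th component $\OO_{E_j}(Z_i-Z_{j-1})$ for $i<j$, and $0$ for $i\geq j$. So $\mathrm R\sHom_\cA(\Delta_j,\Delta_l)$ is $0$ for $l<j$ and $\OO_{E_j}$ for $l=j$. The functors $G\mapsto\Delta_jG:=\Delta_j\otimes_{E_j}G$ therefore give a semiorthogonal decomposition of $\cF=\Perf\cA$ into the categories $\Perf E_j$. As the $E_j$ are smooth rational surfaces, $\cF$ has a full exceptional collection, and hence a silting object.

The functor $P_0\otimes_Z-$ embeds $\Perf Z$ in $\cF$. Let $q\colon\cF\to\cQ$ be the quotient. With $P^\dagger=\mathrm R\sHom_\cA(P,P_0)$ there are triangles
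\begin{equation}\label{eq.Q}
\RG(Z,P^\dagger\Lo M_0)\longrightarrow\RHom(P,M)\longrightarrow\RHom(qP,qM).
\end{equation}
In particular $\cQ$ is finite, with finite dimensional groups $\Hom^i$.

\begin{prop}\label{prop.Q}
The category $\cQ$ has a silting object.
\end{prop}
\begin{proof}
Let $\cF^j$ be generated by $\Perf Z$ and the $\Perf E_l$ with $l>j$. Then $\cF^N=\Perf Z$ and $\cF^1=\cF$. By Lemma \ref{lem.silt} (iii) it suffices to treat each $\cF^{j-1}/\cF^j$. The ideal of $\cA$ generated by the idempotents $i\geq j$ is $\bigoplus_iP_{\max(i,j)}$. It is locally projective, and the quotient ring is the analogue of $\cA$ for $Z_j$. So we may assume $j=N$.

Put $D=E_N$, with inclusion $i\colon D\to Z$. The category $\mathcal S=\cF^{N-1}/\Perf Z$ is generated by the images of the objects $G\in\Perf D$. The localisation of $\Delta_NG$ is the cone of $P_0\Lo_Z(\Delta_NG)_0\to\Delta_NG$. Taking the component $N-1$ gives
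\[\RHom_{\mathcal S}(G',G)=\RHom_D(G',\Phi G),\qquad \Phi G=\cone\bigl(\mathrm Li^*i_*G(-Z_{N-1})\to G\bigr).\]
If $G$ is a vector bundle, $\Phi G$ is thus an extension of $G$, of $G(-Z_{N-1})[1]$, and of a complex in degrees $\leq-2$.

Choose a birational morphism $g\colon D\to B$, where $B$ is $\PP^2$ or a Hirzebruch surface. On $B$ take the full strong exceptional collection $\OO,\OO(1),\OO(2)$, respectively $\OO,\OO(f),\OO(\sigma),\OO(\sigma+f)$, with $f$ a fibre and $\sigma$ a sufficiently positive section. Let $G_1,G_2,\dots$ be the pullbacks. For $a\leq b$ the bundle $G_a^{-1}\otimes G_b$ is effective, so \eqref{eq.chain} gives $H^2(G_a^{-1}\otimes G_b(-Z_{N-1}))=0$. Therefore
\[\Hom^p_{\mathcal S}(G_a,G_b)=0\qquad\text{if $p\geq2$, or if $p=1$ and $a\leq b$.}\]
In particular $G_1$ is presilting. By Lemma \ref{lem.silt} (ii) the same vanishing holds for $G_2,G_3,\dots$ modulo $G_1$. By induction, $\mathcal S_0=\langle G_1,G_2,\dots\rangle$ has a silting object; compare the universal extensions in \cite{HP}.

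It remains to treat $\mathcal S/\mathcal S_0$. Let $V\subset B$ be an affine open set containing the points blown up by $g$, and let $u\colon D^\circ=g^{-1}V\to D$ be the inclusion. Let $\mathcal S^\circ$ be the quotient of $\mathcal S$ by the pullbacks of the complexes supported outside $V$. Since $\Phi$ commutes with $\mathrm Ru_*u^*$, the morphisms in $\mathcal S^\circ$ are given by $\RHom_{D^\circ}(G',\Phi G)$. Now $D^\circ$ has cohomological dimension at most one, and it has a tilting bundle with $\OO$ as a summand \cite[\S3.2]{VdB1}. By the description of $\Phi$, this bundle is silting in $\mathcal S^\circ$. It stays silting in $\mathcal S^\circ/\langle\OO\rangle=\mathcal S/\mathcal S_0$.
\end{proof}

Let $Q=Q_1\oplus\dots\oplus Q_n$ be a basic silting object of $\cQ$. Put $\Pi=\Hom^0(Q,Q)$, and let $J$ be the radical of this finite dimensional algebra.

\begin{prop}\label{prop.lift}
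There is an object $P\in\cF$ with $qP\cong Q$ such that $\Hom^0(P,P)\to\Pi$ is surjective.
\end{prop}
\begin{proof}
By Lemma \ref{lem.K} and localisation, the maps $K_0(\cF)\to K_0(\cQ)$ and $\HH_0(\cF)\to\HH_0(\cQ)=\Pi/[\Pi,\Pi]$ are surjective. As $\HH_0(\cF)$ is spanned by classes of objects, $\Pi/[\Pi,\Pi]$ is spanned by idempotents. Hence
\begin{equation}\label{eq.comm}
J=[\Pi,J].
\end{equation}

Let $\varGamma$ be the quiver of $\Pi$. The $Q_i$, with representatives of the arrows, form a diagram $\rho$ of shape $\varGamma$ in $\cQ$. It suffices to lift $\rho$ to $\cF$. Diagrams in a category $\cC$ form a category with morphism complexes
\[\fib\Bigl(\bigoplus_i\RHom(G_i,H_i)\to\bigoplus_{i\to j}\RHom(G_i,H_j)\Bigr).\]
In it, the composite of two morphisms which are null at each vertex is null. Let $\Nil\cC$ be the thick subcategory generated by the diagrams with zero arrows. Comparing morphisms between generators gives $\Nil\cC=\cC\otimes_\CC\cN$, where $\cN=\Nil(\Perf\CC)$ is generated by the simple representations $s_1,\dots,s_n$.

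First, $\rho\in\Nil\cQ$. Indeed, let $\mathfrak r\subset\CC\varGamma$ be the arrow ideal and suppose $J^m=0$. The maps $\mathfrak r^{2m}\otimes_{\CC\varGamma}\rho\to\mathfrak r^m\otimes_{\CC\varGamma}\rho\to\rho$ are null at each vertex, so their composite is null. Thus $\rho$ is a summand of $(\CC\varGamma/\mathfrak r^{2m})\Lo_{\CC\varGamma}\rho$, which has a finite filtration by diagrams in $\cQ$ with zero arrows.

Next we compute $K_0(\Nil\cQ)$. Let $\mathcal K$ be generated by exceptional objects $x_i,y_i$, whose only other morphisms are
\[\Hom^0(x_i,y_j)=\delta_{ij}\CC h_i\oplus\operatorname{Ext}^1(s_i,s_j).\]
The cones of the $h_i$ have the same dg endomorphism algebra as the $s_i$, so they generate a copy of $\cN$. Inverting the $h_i$ gives $\mathcal K/\cN=\Perf H$ for a path algebra $H$ with $n$ vertices. Tensoring with $\cQ$ yields an exact sequence
\[K_1(\cQ)^{2n}\to K_1(\cQ\otimes H)\to K_0(\Nil\cQ)\to K_0(\cQ)^{2n}\to K_0(\cQ\otimes H).\]
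The groups $K_0$ and $K_1$ of a connective dg algebra are those of its $H^0$; see \cite{BGT}. The relative $K_1$ of the nilpotent ideal $J\otimes H\subset\Pi\otimes H$ is $(J\otimes H)/[\Pi\otimes H,J\otimes H]$ by \cite{Goo}, and this vanishes by \eqref{eq.comm}. Moreover $K_*(H)=K_*(\CC)^n$ by \cite{Wal}. So $K_p(\cQ\otimes H)=K_p(\Pi/J)^n$ for $p=0,1$. In the sequence, the first map is then surjective and the last is the sum map. Hence $K_0(\Nil\cQ)$ is generated by the classes of the objects $G\otimes s_i$ with $G\in\cQ$.

It follows that $K_0(\Nil\cF)\to K_0(\Nil\cQ)$ is surjective. The Verdier quotient $\Nil\cF/\Nil(\Perf Z)$ is a dense subcategory of $\Nil\cQ$. A dense subcategory is determined by its subgroup of $K_0$ \cite[2.1]{Tho}. So this one is all of $\Nil\cQ$, and $\rho$ lifts.
\end{proof}

\begin{lem}\label{lem.approx}
Given $M\in\cF$, the object $P$ in Proposition \ref{prop.lift} can be chosen so that $\Hom^i(P,M)\to\Hom^i(Q,qM)$ is bijective for all $i\geq0$.
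\end{lem}
\begin{proof}
Start with any $P$ and put $A=\tau_{\leq0}\REnd P$. Then $P^\dagger$ is a dg module over $A\otimes_\CC\OO_Z$ with bounded coherent cohomology. Resolve it by modules $A\otimes_\CC\OO_Z(-a)$, which are perfect over $Z$. For any $m$ we obtain an $A$-linear map $C^\vee\to P^\dagger$, with $C$ perfect on $Z$ and with cone in degrees $\leq-m$. It corresponds to an $A$-equivariant map $P\to P_0\otimes C$. Its fibre $P'$ carries an action of $A$ and satisfies $qP'\cong qP$ equivariantly. Since $P'^\dagger$ lives in degrees $\leq-m$, \eqref{eq.Q} gives the claim for $m\gg0$.
\end{proof}

\begin{prop}\label{prop.Z}
The category $\Perf Z$ has a stabilisation with a silting object.
\end{prop}
\begin{proof}
Let $T$ be a silting object in a stabilisation of $\cF$, for instance in $\cF$ itself. After a shift, $q\pi T$ is an extension of objects of $\add Q,\dots,\add Q[w]$ for some $w\geq0$. Choose $P$ by Lemma \ref{lem.approx} for $M=\pi T$, and apply Lemma \ref{lem.move} with $A=\tau_{\leq0}\REnd P$. Since $H^0A\to\Pi$ is surjective, $qP'\to q\pi T$ is the minimal right $\add Q$-approximation. So $w$ drops by one if $w>0$, and $q\pi T'=0$ if $w=0$.

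After finitely many steps we have a silting object $T=e\oplus T'$ with $q\pi T=Q$, such that $\Hom^0(T,T)\to\Pi$ is surjective. Suppose $q\pi G=0$. By adjunction, the perfect $\REnd T$-module $G$ has no maps to shifts of simple $\Pi$-modules. Its minimal resolution therefore involves only indecomposable summands of $T$ which are killed by $q\pi$. The sum of these is a silting object of $\ker q\pi=\pi^{-1}(\Perf Z)$, and this category is a stabilisation of $\Perf Z$.
\end{proof}

\section{The main theorem}\label{sec.main}
\begin{thm}\label{thm.main}
Let $R$ be the complete local ring of an isolated log terminal threefold singularity over $\CC$, with link $L$. The following are equivalent\textup{:}
\begin{enumerate}
\item $H_2(L,\ZZ)$ is torsion free.
\item There is a finite torsion free $R$-module $M\neq0$, locally free on the punctured spectrum, such that $\End_R(M)$ has finite global dimension.
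\item $R$ has an NCR.
\end{enumerate}
\end{thm}

We prove (i) $\Rightarrow$ (ii) in three steps. A \emph{dg resolution} is a connective dg $R$-algebra $\Lambda$ such that $\Perf\Lambda$ is regular and $\Lambda|_U\simeq\sEnd(\mathcal V)$ for a vector bundle $\mathcal V\neq0$. Suppose a regular category is glued from a proper category and either $\Perf Y$ or $\Perf\Lambda$. Then the endomorphism algebra of any silting object in it is a dg resolution, because a silting complex over a commutative local ring is a shifted free module.

\begin{prop}\label{prop.dg}
If $H_2(L,\ZZ)$ is torsion free, then $R$ has a dg resolution.
\end{prop}
\begin{proof}
\emph{A bundle on $Z$.} Let $T$ be a silting object in a stabilisation of $\Perf Z$, shifted so that $\pi T$ has Tor-amplitude in $[-w,0]$. Lemma \ref{lem.move} with $A=\bar R$ and $P=\OO_Z(-a)$, $a\gg0$, lowers $w$ if $w>0$. So we may assume that $\pi T=W_0$ is a vector bundle.

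Choose $a$ such that $W_0$ is $a$-regular in the sense of Castelnuovo--Mumford, and apply the lemma with $P=\OO_Z(-a)$. The new bundle $W_1$ is the kernel of a surjection $\OO_Z(-a)^b\to W_0$ which is surjective on sections in degrees $a$ and $a+1$. By \eqref{eq.van}, $H^1(W_1(a+1))=H^2(W_1(a))=0$, so $W_1$ is $(a+2)$-regular. One more application, with $P=\OO_Z(-a-2)$, gives a stabilisation $\cC'$ and a silting object $T$ such that $W=\pi T$ is $(a+4)$-regular, with an exact sequence
\[0\to W_0^\vee\to\OO_Z(a)^b\to\OO_Z(a+2)^c\to W^\vee\to0.\]
Tensor with $W(j)$. Since $\dim Z=2$ and $H^2(W(a+j))=0$ for $j\geq2$, we get
\begin{equation}\label{eq.W}
H^{>0}(\sEnd(W)(j))=0\qquad(j\geq2).
\end{equation}

\emph{Lifting to $Y$.} The ideal of $Z$ is $\OO_Y(2)$. By \eqref{eq.W} and Grothendieck's existence theorem, $W$ lifts to a vector bundle $\tilde W$ on $Y$. By the theorem on formal functions, $H^{>0}(\sEnd(\tilde W)(2))=0$. Form the homotopy fibre product
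\[\cD=\cC'\times_{\Perf Z}\Perf Y\]
with projections $\rho$ and $\pi$, and put $\tilde T=(T,\tilde W)$. The category $\cD$ is glued from $\Perf Y$ and $\ker\pi$, and $\ker\pi$ is the same as in $\cC'$. For every $G$ in the derived category of $\cD$ there is a triangle
\[\RG(\tilde W^\vee\otimes\pi G(2))\longrightarrow\RHom(\tilde T,G)\longrightarrow\RHom(T,\rho G).\]
Hence $\tilde T$ is presilting.

To see that it generates, take $G_0\in\cD$ and let $G$ be the cone of $\RHom(\tilde T,G_0)\Lo_{\REnd\tilde T}\tilde T\to G_0$. Then $\pi G$ is bounded above with coherent cohomology, and $\RHom(\tilde T,G)=0$. So $N=\RHom(T,\rho G)$ equals $\RG(\tilde W^\vee\otimes\pi G(2))[1]$ and lives in degrees $\leq m$ for some $m$. We have $\pi G|_Z=N\Lo_{\REnd T}W$. By \eqref{eq.W}, the complexes $\RG(Z,W^\vee\otimes\pi G|_Z(2l))$ with $l\geq1$ live in degrees $\leq m$. By formal functions so does $\RG(\tilde W^\vee\otimes\pi G(2))$. Thus $N$ lives in degrees $\leq m-1$, and consequently $N=0$. Then $\rho G=0$, and $\pi G=0$ by Nakayama's lemma. Hence $G=0$, and $\tilde T$ is silting.

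\emph{Regularity.} Write $\ker\pi=\Perf B$ with $B$ connective, and choose $\tilde B$ by Lemma \ref{lem.aus}. The gluing bimodule $\RHom(-,B)$ on $\Perf Y$ is represented by a complex $\mathcal M$ of $B\Lo_R\OO_Y$-modules. It has bounded coherent cohomology, because each $\RG(\mathcal M(j))$ has finite total cohomology. For $l\gg0$ the complex $\tilde{\mathcal M}=\tau_{\geq-l}(\tilde Be\Lo_B\mathcal M)$ is bounded coherent with $e\tilde{\mathcal M}=\mathcal M$. Glue $\Perf Y$ and $\Perf\tilde B$ along $\tilde{\mathcal M}$. The result is regular and contains $\cD$, with quotient $\Perf\tilde B/\langle e\tilde B\rangle$. It has a silting object by Lemma \ref{lem.silt} (ii) and (iii).
\end{proof}

\begin{lem}\label{lem.order}
If $R$ has a dg resolution, then it has one which is an ordinary torsion free $R$-algebra.
\end{lem}
\begin{proof}
Let $\Lambda=\REnd T$ be a dg resolution with cohomology in degrees $[\delta,0]$. Fix $n\gg0$. The ring $\End_R(\bigoplus_{j\leq n}R/\fm^j)$ has finite global dimension \cite{Aus}. Let $w_j$ be its projective modules, with $w_0=0$. Glue its category of perfect complexes to $\Perf\Lambda$ by
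\[\RHom(T,w_j)=N_j:=\tau_{\geq\delta}(\Lambda\Lo_RR/\fm^j),\qquad\RHom(w_j,T)=0.\]
The result is regular. Put $e_j=\fib(T\to w_j)$. Then $\RHom(e_i,e_j)$ is an extension of $\Hom_R(R/\fm^i,R/\fm^j)$ by $\fib(\Lambda\to N_j)$, and lives in degrees $[\delta,0]$. So $\bigoplus_{j=0}^ne_j$ is silting. For $j<n$ choose a right $\add e_n$-approximation $d_j\colon e_n^{a_j}\to e_j$ whose first component is the canonical map. Put $T_j=\fib d_j$ and $T_n=e_n$. By Lemma \ref{lem.silt} (i), $\Lambda'=\REnd(\bigoplus T_j)$ is a dg resolution.

\emph{Suppose $\delta<0$.} We claim that $\Lambda'$ lives in degrees $[\delta+1,0]$. The module $H^\delta\Lambda$ has finite length, so it embeds in $H^\delta N_n$ by Artin--Rees. Thus $\RHom(e_i,e_n)$ lives in degrees $\geq\delta+1$, and then so does $\RHom(e_i,T_j)$. The complex $\RHom(w_i,T_j)[1]$ is $\Hom(w_i,w_n)^{a_j}\to\Hom(w_i,w_j)$ in degrees $0,1$ (for $j=n$ it is $\Hom(w_i,w_n)$). It embeds termwise in the one for $i=n$. So the fibre of the canonical map $\RHom(e_i,T_j)\to\RHom(e_n,T_j)$ lives in degrees $\geq1$. In particular composition with $d_i$ is injective on $\Hom^{\delta+1}(e_i,T_j)$. The cone $\RHom(T_i,T_j)$ therefore lives in degrees $\geq\delta+1$. By induction we reach $\delta=0$.

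\emph{Suppose $\delta=0$.} Replace $\Lambda$ by its ring of $2\times2$ matrices, with matrix units $\epsilon_{ab}$, before making the construction. We claim that $\Lambda'$ is ordinary and torsion free. Let $\tau\subset\Lambda$ be the torsion ideal, and let $\tr\colon\Lambda\to\Gamma(U,\OO)=R$ be the trace. It shows that $R/\fm^j\to\Lambda/\fm^j\Lambda$ is injective, whence
\[\RHom(e_i,e_j)=(\fm^j:\fm^i)+\fm^j\Lambda\subseteq\Lambda.\]
Composition is multiplication, and the canonical maps are $1$. By the trace and Artin--Rees, $\Lambda_n=R+\fm^n\Lambda$ is torsion free.

Maps between the two-term complexes $T_i$ are computed in the homotopy category. Those in degree $-1$ vanish since $d_i=(1,c_2,\dots)$. Those from $T_n$ form a submodule of a free $\Lambda_n$-module. For $i<n$, a chain map $T_i\to T_j$ is determined by its component $u\colon e_n^{a_i}\to e_n^{a_j}$, where $a_n=1$. Suppose its homotopy class is torsion. Then $u\equiv u_1d_i$ modulo $\tau$, where $u_1$ is the first column. The entries of $d_i$ generate $R+\fm^i\Lambda$ over $\Lambda_n$. So each entry $y$ of $u_1$ satisfies $y\fm^i\epsilon_{12}\subseteq\Lambda_n+\tau$. Write $y\in r+\fm^n\Lambda$ with $r\in R$, multiply by $\epsilon_{21}$, and take traces. This gives $r\fm^i\subseteq\fm^n$. Hence $u_1$ is a map $e_i\to e_n^{a_j}$. Now $u-u_1d_i$ has entries in $\Lambda_n\cap\tau=0$, so the chain map is null-homotopic.
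\end{proof}

\begin{lem}\label{lem.module}
Let $\Lambda$ be a finite torsion free $R$-algebra with $\Lambda|_U\cong\sEnd(\mathcal V)$. Then $\Lambda\cong\End_R(M)$ for a finite torsion free module $M$ with $M|_U\cong\mathcal V$.
\end{lem}
\begin{proof}
Put $M_0=\Gamma(U,\mathcal V)$ and $\Lambda_0=\End_R(M_0)$. Then $\fm^c\Lambda_0\subseteq\Lambda\subseteq\Lambda_0$ for some $c$. Let $m_0,\dots,m_r$ generate the reflexive module $M_0$, and let $x,y\in\fm$ be an $M_0$-regular sequence. Put $v=\sum x^{ai}y^{a(r-i)}m_i$. If $\phi\in\Lambda_0$ kills $v$, then $\phi M_0\subseteq(x^a,y^a)M_0$, since regular sequences are quasi-regular. For $a\gg0$ this implies $\phi\in\fm^c\Lambda_0$, by Artin--Rees.

Choose $l$ with $\Lambda_0v\cap\fm^lM_0\subseteq\fm^c\Lambda_0v$, and put $M=\Lambda v+\fm^lM_0$. This is a $\Lambda$-module with reflexive hull $M_0$. An endomorphism of $M$ is an element $\phi\in\Lambda_0$ with $\phi v\in M$. Then $\phi v\in\Lambda v$ by the choice of $l$, and $\phi\in\Lambda$ by the choice of $a$.
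\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Assume (i). Proposition \ref{prop.dg} and Lemma \ref{lem.order} give a torsion free algebra $\Lambda$ whose simple modules are perfect. So it has finite global dimension, and Lemma \ref{lem.module} gives (ii). Clearly (ii) implies (iii).

Assume (iii), with $\Lambda=\End_R(M)$. Let $G_1$ be the $K_1$ of the category of coherent $\Lambda|_U$-modules. Localisation and d\'evissage give an exact sequence $K_1(\Lambda)\to G_1\to\ZZ^s$, where $s$ is the number of simple modules. As $\Lambda$ is semilocal, $K_1(\Lambda)$ is a quotient of $\Lambda^*$. Every unit $\lambda$ has roots of all orders in $R[\lambda]$, which is a product of complete local rings with residue field $\CC$. So the torsion of $G_1$ lies in a divisible subgroup.

The functors $M\Lo-$ and $\mathrm R\sHom_\Lambda(M,-)$ induce maps $K_1(U)\to G_1\to K_1(U)$. The composite is multiplication by a class of rank one in $K_0(U)$, which is a unit. Hence the torsion of $K_1(U)$ also lies in a divisible subgroup.

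Fix a prime $\ell$. The $\ell$-adic \'etale $K$-theory of $U$ is the $\ell$-adic topological $K$-theory of $L$. By the above, the map $K_1(U)\to K^1(L)\otimes\ZZ_\ell$ kills the torsion. On the other hand, the residue fields of $U$ have cohomological dimension at most $3$. The Quillen--Lichtenbaum theorem then says that algebraic and \'etale $K$-theory modulo $\ell$ agree in degrees $\geq2$; see \cite[1.2]{CM}. So $K_2(U;\ZZ/\ell)\to K^0(L;\ZZ/\ell)$ is surjective. By the Bockstein sequences, every element of order $\ell$ in $K^1(L)$ comes from torsion in $K_1(U)$. Therefore $K^1(L)$ is torsion free.

Finally, in the Atiyah--Hirzebruch spectral sequence of the oriented $5$-manifold $L$ the groups $H^3$ and $H^5$ survive. The subgroup $H^5(L)=\ZZ$ of $K^1(L)$ is split off by the fundamental class of the stable complex structure. Thus $H^3(L,\ZZ)$ embeds in $K^1(L)$, and (i) follows.
\end{proof}

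\begin{rem}
Some authors require the module in an NCR to be reflexive; cf.\ \cite{SVdB}. The module constructed here is in general only torsion free. We do not know whether it can always be chosen reflexive.
\end{rem}

\section{An application to smoothings of rational double points}\label{sec.rdp}
Let $t\colon X\to\Spec\CC[[t]]$ be a smoothing of an RDP. Every isolated cDV singularity arises in this way. The Milnor fibre $F$ is simply connected. Up to the sign of the form, $\mathsf Q=H_2(F)$ is the root lattice and $\mathsf P=H_2(F,\partial F)$ is the weight lattice. The monodromy is an element $w$ of the Weyl group \cite{Bri}.

\begin{thm}\label{thm.cdv}
The total space $X$ has an NCR if and only if $w=s_{\alpha_1}\cdots s_{\alpha_r}$ for roots $\alpha_1,\dots,\alpha_r$ which are part of a $\ZZ$-basis of $\mathsf Q$.
\end{thm}
These $w$ are the parabolic quasi-Coxeter elements; cf.\ \cite{BGRW}.
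\begin{proof}
The singularity $X$ is isolated and terminal, so Theorem \ref{thm.main} applies. Its link is an open book with page $F$. The sequence of the pair $(L,F)$ identifies $H_2(L)$ with the cokernel of the variation map, that is, with $\mathsf Q/(1-w)\mathsf P$.

By \cite[\S2]{Car}, $w=s_{\alpha_1}\cdots s_{\alpha_r}$ for some linearly independent roots. For any such expression, let $\mathsf Q'$ be the lattice they span and $d$ the order of the torsion subgroup of $\mathsf Q/\mathsf Q'$. For $x\in\mathsf P$,
\[x-wx=\textstyle\sum_i(s_{\alpha_{i+1}}\cdots s_{\alpha_r}x,\alpha_i)\,\alpha_i.\]
The coefficients are obtained from the numbers $(x,\alpha_i)$ by an integral unitriangular matrix. The image of $\mathsf P=\Hom(\mathsf Q,\ZZ)$ in $\Hom(\mathsf Q',\ZZ)$ has index $d$. So $(1-w)\mathsf P$ has index $d$ in $\mathsf Q'$, and the torsion subgroup of $H_2(L)$ has order $d^2$. It vanishes exactly when the $\alpha_i$ extend to a basis.
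\end{proof}

\begin{ex}
In type $\mathrm A_n$, writing each cycle of a permutation as a product of transpositions shows that the condition always holds. So every isolated $\mathrm{cA}_n$ singularity has an NCR. This also follows from Kn\"orrer periodicity and the case of curves; cf.\ \cite{DFI}.
\end{ex}

\begin{ex}\label{ex.E8}
For $X\colon x^2+y^3+z^5+t^n=0$ the monodromy is the $n$-th power of a Coxeter element of $\mathrm E_8$. All its eigenvalues are primitive roots of unity of order $m=30/\gcd(n,30)$. If $m=1$ then $H_2(L)=\ZZ^8$. If $m>1$ then $H_2(L)$ has order $\det(1-w)=\Phi_m(1)^{8/\varphi(m)}$, where $\Phi_m$ is the cyclotomic polynomial. Hence $X$ has no NCR for $m=2,3,5$. For $m=6,10,15,30$ it has an NCR, although for $n\geq2$ it has no small resolution and no crepant NCR.
\end{ex}

\end{document}
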